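# Finding Longer Paths in Directed Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract**

The LONGEST PATH problem asks for a path with as many vertices as possible in a given $n$-vertex graph. For directed graphs, the best known polynomial-time guarantee has been that of Alon, Yuster and Zwick [*JACM, 1995*]. Their algorithm finds a path on $\log n$ vertices if one exists, which gives approximation ratio $\mathcal{O}(n/\log n)$. Björklund, Husfeldt and Khanna [*ICALP, 2004*] found paths on $\Omega(\log^2 n/\log\log n)$ vertices in Hamiltonian digraphs of bounded outdegree, and gave evidence that $\log^{2+\varepsilon} n$ vertices are out of reach. For general digraphs this left the exponent of the logarithm between 1 and 2.

We close this gap. Let $L$ be the number of vertices on a longest path of an arbitrary digraph. We give a deterministic polynomial-time algorithm that finds a path on $\Omega(\min\{L,\ \log n\log L/\log\log n\})$ vertices. Its approximation ratio is therefore $\mathcal{O}(n\log\log n/\log^2 n)$. The exponent 2 cannot be increased unless 3-SAT with $m$ clauses is solvable in time $2^{\mathcal{O}(m^{1-\delta})}$ for some $\delta>0$. The algorithm uses a known subroutine for long paths between two vertices to gain $\log n$ vertices at a time, and a recursive decomposition into strong components to add these gains up.

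## 1 Introduction

We study how long a path can be found in a directed graph in polynomial time. The input of DIRECTED LONGEST PATH is a digraph $G$ on $n$ vertices, and $L$ denotes the largest number of vertices on a path of $G$. An algorithm has *approximation ratio* $r(n)$ if it always returns a path on at least $L/r(n)$ vertices.

The COLOR-CODING method of Alon et al. [1] finds a path on $k$ vertices in time $2^{\mathcal{O}(k)}n^{\mathcal{O}(1)}$. With $k=\log n$ this gives ratio $\mathcal{O}(n/\log n)$. The base of the exponential was later reduced by the algebraic algorithms of Koutis [13] and Williams [17], and for deterministic algorithms most recently by Nederlof [15]. These improvements affect the ratio by a constant factor only. There is a reason for this: Koana and Kumabe [12] showed that directed $k$-PATH can be solved in time $2^{o(k)}n^{\mathcal{O}(1)}$ if and only if $\mathrm{FPT}=\mathrm{W}[1]$. Undirected graphs behave differently, since Gabow [9] and Gabow and Nie [11] find paths of superpolylogarithmic length in them whenever $L$ is large.

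The closest earlier work is that of Björklund, Husfeldt and Khanna [3]. They proved that ratio $n^{1-\varepsilon}$ is NP-hard to achieve. Under the Exponential Time Hypothesis (ETH) they also ruled out finding paths on $\omega(\log^2 n)$ vertices, even in Hamiltonian digraphs. On the positive side, they found paths on $\Omega(\log^2 n/\log\log n)$ vertices in digraphs that are Hamiltonian *and* have bounded outdegree. Their algorithm repeatedly appends a short path that keeps many vertices reachable. It needs the degree bound to enumerate the short paths, and Hamiltonicity to conclude that a large reachable set contains a long path. To our knowledge, no guarantee beyond $\mathcal{O}(\log n)$ vertices was known for general digraphs, or even for Hamiltonian digraphs of unbounded outdegree.

We remove both assumptions. For every $k\ge 2$ we give a deterministic algorithm, running in time $2^{\mathcal{O}(k)}n^{\mathcal{O}(1)}$, that finds a path on

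$$\Omega\left(\min\left\{L,\ \frac{k\log L}{\log(k\log L)}\right\}\right)$$

vertices (Theorem 1). The first vertex of the path may be prescribed. Taking $k=\lceil\log n\rceil$ gives a polynomial-time algorithm with ratio $\mathcal{O}(n\log\log n/\log^2 n)$ (Theorem 2). It finds $\Omega(\log^2 n/\log\log n)$ vertices whenever $L\ge n^{\Omega(1)}$, and $\omega(\log n)$ vertices as soon as $L\geq(\log n)^{\omega(1)}$.

ETH has recently been refuted [16], so the lower bound of [3] has to be restated. The new algorithms for 3-SAT on $N$ variables take time $2^{\mathcal{O}(N\log\log N/\sqrt{\log N})}$; see [5]. The argument of [3] still shows that ratio $n/\log^{2+\varepsilon}n$ would give a far stronger bound, namely $2^{\mathcal{O}(m^{1-\delta})}$ for formulas with $m$ clauses (Proposition 2). Unless such an algorithm exists, our result determines the polynomial-time approximability of DIRECTED LONGEST PATH up to a factor $(\log n)^{o(1)}$.

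We re-derive one known subroutine (Lemma 2) using the approach of Fomin, Lokshtanov, Raman, Rao and Saurabh [7] to SUBGRAPH ISOMORPHISM. They encode all homomorphisms of a pattern in one polynomial that is cheap to evaluate, and recover the injective ones by isolating its multilinear terms. Only this last step is expensive, and its cost depends on the number of pattern vertices that must be kept distinct. We keep this number at $\mathcal{O}(k)$ and obtain the rest of the injectivity from the structure of the host graph.

Concretely, we decompose the digraph by repeatedly deleting a vertex and splitting what remains into strong components, as in the definition of Eggan's cycle rank [4]. We enter each component by a path that has not touched it before, so that whatever we later find inside it can be appended. Lemma 2 lets us make this entry path $k$ vertices longer whenever that is possible. The new step is Lemma 4. It shows that some component can always be entered in this way while the length of the longest available path drops by only a factor polynomial in the length of our output. For $k=\lceil\log n\rceil$, the gain can therefore be collected $\Omega(\log L/\log\log n)$ times.

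## 2 Preliminaries

Logarithms are in base 2. Digraphs have no loops or parallel arcs. For a digraph $G$ and $X\subseteq V(G)$, we write $G[X]$ for the subgraph induced by $X$.

**Paths and Strong Components:** A *path* is directed and has no repeated vertex, and $|P|$ is the number of vertices of the path $P$. We write $\mathrm{lp}(X)$ for the maximum of $|P|$ over all paths $P$ in $G[X]$. If $P$ ends at the first vertex of $Q$ and the two paths share no other vertex, then $P\cdot Q$ is their concatenation, which has $|P|+|Q|-1$ vertices.

The *condensation* of a digraph is the acyclic digraph obtained by contracting each strong component to a node. A path that leaves a strong component never returns to it. Conversely, every path in the condensation can be expanded in polynomial time to a path of the digraph that visits the same components.

**The Homomorphism Polynomial:** Let $F_j$ be the path $1\to2\to\cdots\to j$. A *homomorphism* from $F_j$ to a digraph $H$ is a map $\phi:\{1,\dots,j\}\to V(H)$ that sends arcs to arcs. The injective ones are the paths of $H$ on $j$ vertices. Given lists $A_1,\dots,A_j\subseteq V(H)$, we use the polynomial of [7] in the form

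$$\mathcal{P}(x)=\sum_{\phi}\ \prod_{i=1}^{j}x_{\phi(i)},$$

where $\phi$ ranges over the homomorphisms with $\phi(i)\in A_i$ for all $i$. Let $[\cdot]$ denote the Iverson bracket. Then $\mathcal{P}=\sum_v p_{j,v}$, where

$$p_{1,v}=[v\in A_1]\,x_v,\qquad p_{i,v}=[v\in A_i]\,x_v\sum_{uv\in E(H)}p_{i-1,u}. \tag{1}$$

**Perfect Hash Families:** We use the following construction of Naor, Schulman and Srinivasan.

**Proposition 1** ([14]). *Given an $n$-element set $V$ and an integer $q$, one can construct in deterministic time $2^{\mathcal{O}(q)}n^{\mathcal{O}(1)}$ a family of maps $V\to\{1,\dots,q\}$ such that every subset of $V$ of size at most $q$ is mapped injectively by some member.*

## 3 Algorithm for Finding a Long Path Between Two Vertices

In this section we find a path with *at least* $k$ vertices between two given vertices, in time single-exponential in $k$. The path itself may be much longer than $k$. This result is known [6], and it builds on algorithms for long directed cycles [10, 18]. We derive it from the homomorphism polynomial to keep the paper self-contained. The first step is the inclusion–exclusion sieve used in [2, 7].

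**Lemma 1.** *Let $H$ be an $n$-vertex digraph with a coloring $h$ of its vertices, let $a,v\in V(H)$, and let $S$ be a set of $j$ colors, where $j\ge 2$. In time $2^j(n+j)^{\mathcal{O}(1)}$ one can find a path from $a$ to $v$ on $j$ vertices that uses every color of $S$ exactly once, if there is one.*

*Proof.* Let $A_1=\{a\}$ and $A_j=\{v\}$, and let all other lists be $V(H)$. For $X\subseteq S$, let $\mathcal{P}(X)$ be the value of $\mathcal{P}$ when $x_u=[h(u)\in X]$ for all $u$. It can be computed in polynomial time by Equation (1). Consider

$$\sum_{X\subseteq S}(-1)^{j-|X|}\,\mathcal{P}(X). \tag{2}$$

A homomorphism whose image has color set $C$ contributes $\sum_{C\subseteq X\subseteq S}(-1)^{j-|X|}$ to this sum. The contribution is 1 if $C=S$ and 0 otherwise. A map from $j$ positions onto $j$ colors is injective, so (2) counts exactly the required paths.

If the count is positive, we shrink the lists $A_2,\dots,A_{j-1}$ to single vertices one after another, each time keeping the count positive. The resulting lists describe a path. □

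Next we show that it is enough to enforce injectivity on an initial part of the path.

**Lemma 2** ([6]). *Given an $n$-vertex digraph $H$, distinct vertices $a,e$ and an integer $k\ge2$, one can find in deterministic time $2^{\mathcal{O}(k)}n^{\mathcal{O}(1)}$ a path from $a$ to $e$ with at least $k$ vertices, if there is one.*

*Proof.* Apply Proposition 1 with $q=2k$. We go through every coloring $h$ in the family, every set $S$ of at least $k$ colors, and every vertex $v$. For each choice we use Lemma 1 to look for a path $Q$ from $a$ to $v$ with color set $S$. If $Q$ is found, we search for a path from $v$ to $e$ that meets $Q$ only in $v$, and on success we return the concatenation. Every returned path is valid, and the running time is as claimed.

Suppose that a solution exists, and let $y_1,\dots,y_\ell$ be one with $\ell\geq k$ minimum. If $\ell\le 2k$, then some $h$ is injective on all its vertices. The algorithm succeeds with the corresponding color set and $v=e$.

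Now let $\ell>2k$. Take $h$ injective on the first $k$ and the last $k$ vertices together, and put $S=h(\{y_1,\dots,y_k\})$ and $v=y_k$. For this choice Lemma 1 returns a path $Q$. It avoids the last $k$ vertices of the solution, since their colors are not in $S$.

We claim that $Q$ avoids all of $y_{k+1},\dots,y_\ell$. Otherwise, let $p>k$ be the largest index with $y_p\in V(Q)$, so that $p\le\ell-k$. Let $y_p$ be the $i$th vertex of $Q$, where $i\le k<p$. Following $Q$ to $y_p$ and continuing with $y_{p+1},\dots,y_\ell$ gives a path from $a$ to $e$ with $i+\ell-p$ vertices. This number is greater than $k$ and smaller than $\ell$, contrary to the choice of $\ell$. Hence $Q$ can be completed to $e$, and the algorithm succeeds. □

## 4 Algorithm for Approximating a Longest Path

We describe the algorithm for paths that start at a prescribed vertex $s$. Until Theorem 2, $L$ denotes the largest number of vertices on such a path. Fix an integer $k\ge2$.

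Delete all vertices that are not reachable from $s$, and add an arc from every other vertex to $s$. This does not change the set of paths starting at $s$. So we may assume that $G$ is strongly connected.

### 4.1 Building the Decomposition

We construct a rooted tree $T$ from the top down. Each node $\tau$ has a vertex set $K_\tau$ and a path $P_\tau$ starting at $s$. The last vertex of $P_\tau$ is denoted by $r_\tau$. We maintain the invariant

$$G[K_\tau]\text{ is strongly connected}\quad\text{and}\quad V(P_\tau)\cap K_\tau=\{r_\tau\}. \tag{3}$$

Thus any path in $G[K_\tau]$ that starts at $r_\tau$ can be appended to $P_\tau$.

The root has the set $V(G)$ and the one-vertex path $s$. A node $\tau$ has one child $\sigma$ for each strong component of $G[K_\tau\setminus\{r_\tau\}]$, and $K_\sigma$ is the vertex set of that component. We choose $P_\sigma$ to be a longest among the following candidates.

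1. The path $P_\tau\cdot Y$, where $Y$ is a shortest path in $G[K_\tau]$ from $r_\tau$ to the set $K_\sigma$.
2. For every proper ancestor $\alpha$ of $\sigma$ and every $e\in K_\sigma$, the path $P_\alpha\cdot Y$. Here $Y$ is a path from $r_\alpha$ to $e$ with at least $k+1$ vertices in $G[(K_\alpha\setminus K_\sigma)\cup\{e\}]$. We find $Y$ by Lemma 2 if it exists.

The first candidate always exists, because $G[K_\tau]$ is strongly connected. By (3) for the ancestors of $\sigma$, every candidate is a path that meets $K_\sigma$ in its last vertex only. Hence (3) holds for $\sigma$. Note that the choice of $P_\sigma$ also determines the vertex $r_\sigma$ that is deleted next.

The algorithm records the following paths, all of which start at $s$.

- For every node $\tau$ and every $v\in K_\tau$, the path $P_\tau\cdot Y$, where $Y$ is a shortest path from $r_\tau$ to $v$ in $G[K_\tau]$. For $v=r_\tau$ this is $P_\tau$ itself.
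- For every node $\tau$, a path $P_\tau\cdot Y$, where $Y$ lies in $G[K_\tau]$, starts at $r_\tau$, and meets as many of the sets of the children of $\tau$ as possible. To find $Y$, delete the arcs entering $r_\tau$ from $G[K_\tau]$ and take a longest path in the condensation. This path starts at $\{r_\tau\}$, which is the only source.
- A path with at least $\min\{k,L\}$ vertices. It is found by applying Lemma 2 with $a=s$, every other end vertex, and every length bound from 2 to $k$.

The output is a longest recorded path, and **$D$ denotes its number of vertices**.

The set $K_\tau$ is the disjoint union of $\{r_\tau\}$ and the sets of the children of $\tau$. By induction, every vertex of $K_\tau$ equals $r_\sigma$ for exactly one node $\sigma$ in the subtree rooted at $\tau$. In particular $T$ has at most $n$ nodes. The algorithm therefore makes polynomially many calls to Lemma 2 and runs in time $2^{\mathcal{O}(k)}n^{\mathcal{O}(1)}$.

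### 4.2 Bounding the Longest Path

We now bound $L$ in terms of $D$. The recorded paths give three simple bounds on the decomposition.

**Lemma 3.** *The following hold for every node $\tau$.*

*(a) Every vertex of $G$ belongs to $K_\sigma$ for at most $D$ nodes $\sigma$.*

*(b) Every vertex of $K_\tau$ is reachable from $r_\tau$ in $G[K_\tau]$ by a path with at most $D$ vertices.*

*(c) Every path in $G[K_\tau\setminus\{r_\tau\}]$ meets the sets of at most $D$ children of $\tau$, and it meets each of them in a subpath.*

*Proof.* The nodes whose sets contain a given vertex lie on one root-to-leaf path of $T$. The first candidate ensures that $|P_\sigma|>|P_\tau|$ whenever $\sigma$ is a child of $\tau$. Since $1\le|P_\sigma|\le D$ for all nodes, (a) follows.

Part (b) holds because of the recorded paths of the first kind. In (c), the sets of the children are the strong components of the graph in question, so the path meets each of them in a subpath. The components it visits form a path in the condensation. Their number is at most $D$ because of the recorded paths of the second kind. □

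The next lemma is the core of the analysis. A direct induction using Lemma 3 would lose a factor polynomial in $D$ at every level of $T$. We show that this factor has to be paid only once for every $k$ vertices gained.

**Lemma 4.** *Let $\tau$ be a node. Let $\mu$ be the maximum of $\mathrm{lp}(K_\sigma)$ over all descendants $\sigma$ of $\tau$ with $|P_\sigma|\ge|P_\tau|+k$, and put $\mu=1$ if there is no such descendant. Then*

$$\mathrm{lp}(K_\tau)\le 2k^2D^4\mu.$$

*Proof.* Let $W$ be a longest path in $G[K_\tau]$ among those that start at $r_\tau$.

**Claim 1.** $\mathrm{lp}(K_\tau)\le D\,|W|$.

*Proof.* Let $Y$ be a longest path in $G[K_\tau]$. By Lemma 3(b), there is a path $C$ in $G[K_\tau]$ from $r_\tau$ to the first vertex of $Y$ with $|C|\le D$. Cut $Y$ just before each of its vertices that lies on $C$. This gives at most $D$ subpaths. Each of them starts at a vertex $y$ of $C$ and contains no other vertex of $C$. Following $C$ to $y$ and then following the subpath gives a path that starts at $r_\tau$. Hence every subpath has at most $|W|$ vertices. □

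Let $Q$ be the set of the first $k$ vertices of $W$, or all of $V(W)$ if $|W|<k$. Let $U$ be the set of nodes $\sigma$ in the subtree rooted at $\tau$ with $K_\sigma\cap Q\neq\emptyset$, and let

$$Z=\{r_\sigma:\sigma\in U\}.$$

Since $r_\tau\in Q$, we have $\tau\in U$. The parent of every other node of $U$ is also in $U$. By Lemma 3(a),

$$|Z|=|U|\le kD. \tag{4}$$

Call a node a *frontier node* if it is not in $U$ but its parent is. The sets of the frontier nodes partition $K_\tau\setminus Z$, and none of them meets $Q$.

**Claim 2.** *If $\sigma$ is a frontier node and $W$ meets $K_\sigma$, then $\mathrm{lp}(K_\sigma)\le\mu$.*

*Proof.* Let $e$ be the first vertex of $W$ in $K_\sigma$. As $K_\sigma\cap Q=\emptyset$, the initial part of $W$ ending at $e$ has at least $k+1$ vertices. It is a path from $r_\tau$ to $e$ in $G[(K_\tau\setminus K_\sigma)\cup\{e\}]$. So when $P_\sigma$ was chosen, there was a candidate of the second kind with $\alpha=\tau$. This candidate has at least $|P_\tau|+k$ vertices, and hence so does $P_\sigma$. The claim follows from the definition of $\mu$. □

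**Claim 3.** *Every subpath $Y$ of $W$ that avoids $Z$ has at most $|U|D\mu$ vertices.*

*Proof.* We first show that for every node $\sigma$ that is in $U$ or is a frontier node, the vertices of $Y$ in $K_\sigma$ form a subpath of $Y$, possibly empty. This is clear for $\sigma=\tau$. Suppose it holds for some $\sigma\in U$. The subpath avoids $r_\sigma\in Z$, so it is a path in $G[K_\sigma\setminus\{r_\sigma\}]$. By Lemma 3(c), the statement holds for all children of $\sigma$. Moreover, $Y$ meets the sets of at most $D$ of these children.

Every frontier node is a child of a node of $U$. Hence $Y$ meets the sets of at most $|U|D$ frontier nodes, and these sets cover $V(Y)$. Its intersection with each of them is a path, which has at most $\mu$ vertices by Claim 2. □

The first vertex of $W$ lies in $Z$, so deleting $Z$ from $W$ leaves at most $|Z|$ subpaths. By Claim 3 and Equation (4),

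$$|W|\le|Z|+|Z|\,|U|D\mu\le 2k^2D^3\mu.$$

Together with Claim 1, this proves the lemma. □

We can now state and prove the main result.

**Theorem 1.** *Let $G$ be an $n$-vertex digraph, $s$ a vertex of $G$, and $k\ge2$ an integer. Let $L$ be the largest number of vertices on a path starting at $s$. There is a deterministic algorithm, running in time $2^{\mathcal{O}(k)}n^{\mathcal{O}(1)}$, that returns a path starting at $s$ with $D\ge\min\{k,L\}$ vertices. If $L\ge k$, then also*

$$D\ \ge\ \frac{k\log L}{14\log(k\log L)}.$$

*Proof.* The running time and the bound $D\ge\min\{k,L\}$ were established in Section 4.1. Put $\beta=2k^2D^4$. We show by induction from the leaves of $T$ that every node $\tau$ satisfies

$$\mathrm{lp}(K_\tau)\le\beta^{\,1+(D-|P_\tau|)/k}. \tag{5}$$

By the induction hypothesis, a descendant $\sigma$ with $|P_\sigma|\ge|P_\tau|+k$ has $\mathrm{lp}(K_\sigma)\le\beta^{(D-|P_\tau|)/k}$. The right-hand side is at least 1 because $|P_\tau|\le D$. So it bounds the number $\mu$ of Lemma 4 in all cases, and Lemma 4 gives (5).

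Applying (5) to the root yields $L\le\beta^{1+D/k}$. Suppose that $L\ge k$. Then $D\ge k\ge2$, and therefore $\beta\le D^7$ and $1+D/k\le 2D/k$. Taking logarithms, we obtain

$$k\log L\le14\,D\log D.$$

If $D\le k\log L$, then $\log D\le\log(k\log L)$ and the claimed bound follows. If $D>k\log L$, the bound holds because $\log(k\log L)\ge1$. □

**Theorem 2.** *Let $G$ be an $n$-vertex digraph whose longest path has $L\ge 2$ vertices. In deterministic polynomial time one can find a path on*

$$\Omega\left(\min\left\{L,\ \frac{\log n\,\log L}{\log\log n}\right\}\right)$$

*vertices. In particular,* DIRECTED LONGEST PATH *can be approximated in polynomial time with ratio $\mathcal{O}(n\log\log n/\log^2 n)$.*

*Proof.* We may assume that $n\ge4$. Apply Theorem 1 with $k=\lceil\log n\rceil$ to every start vertex, and return the longest path found. This takes polynomial time.

If $L<k$, the result is a longest path. Otherwise the first statement follows from $\log(k\log L)=\mathcal{O}(\log\log n)$. In that case the ratio is

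$$\mathcal{O}\left(\frac{L}{\log L}\cdot\frac{\log\log n}{\log n}\right),$$

and $L/\log L=\mathcal{O}(n/\log n)$ for $2\le L\le n$. □

### 4.3 Optimality of the Exponent

The following statement is the lower bound of Björklund et al. [3], under an assumption that is not affected by the refutation of ETH. We claim no novelty for it. Since it is not stated in this form in [3], we prove it in the Appendix by a variant of their tree construction.

**Proposition 2** (after [3]). *Let $c,\varepsilon>0$. Suppose that a polynomial-time algorithm finds a path on at least $c\log^{2+\varepsilon}n$ vertices in every sufficiently large $n$-vertex digraph with $L\ge n/2$. Then 3-SAT with $m$ clauses can be solved in time $2^{\mathcal{O}(m^{1/(1+\varepsilon)})}$.*

Any polynomial-time algorithm with ratio $\mathcal{O}(n/\log^{2+\varepsilon}n)$ satisfies the hypothesis of Proposition 2.

## 5 Conclusion

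We gave a polynomial-time algorithm that finds a path on $\Omega(\min\{L,\log n\log L/\log\log n\})$ vertices in every digraph. It improves the approximation ratio of DIRECTED LONGEST PATH from $\mathcal{O}(n/\log n)$ to $\mathcal{O}(n\log\log n/\log^2n)$. The exponent 2 is optimal unless 3-SAT can be solved in time $2^{\mathcal{O}(m^{1-\delta})}$ for some $\delta>0$. The known subroutine of Lemma 2 supplies $\log n$ vertices at a time, and the decomposition into strong components keeps the pieces disjoint.

We have not determined the lower-order factors. The factor $\log\log n$ in our bound comes from the polynomial loss in Lemma 4. Can a path on $\Omega(\log^2 n)$ vertices be found in polynomial time in every Hamiltonian digraph?

## 6 Appendix

### 6.1 Proof of Proposition 2

*Proof.* The reduction of Fortune, Hopcroft and Wyllie [8] turns a 3-CNF formula with $m$ clauses into a digraph $H$ on $b=\mathcal{O}(m)$ vertices with distinct terminals $s_1,t_1,s_2,t_2$. The formula is satisfiable if and only if $H$ has vertex-disjoint paths from $s_1$ to $t_1$ and from $s_2$ to $t_2$.

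We define digraphs $G_0,G_1,\dots$, each with an *entrance* and an *exit*. The digraph $G_0$ is a path on $b$ vertices from its entrance to its exit. The digraph $G_i$ consists of a copy of $H$, two copies $G'$ and $G''$ of $G_{i-1}$, and three further arcs:

- from $t_1$ to the entrance of $G'$;
- from the exit of $G'$ to the entrance of $G''$;
- from the exit of $G''$ to $s_2$.

Its entrance is $s_1$ and its exit is $t_2$. Thus $G_d$ has $n=b(2^{d+1}-1)$ vertices.

If the formula is satisfiable, then by induction $G_d$ has a path from its entrance to its exit with at least $b2^d>n/2$ vertices.

Suppose the formula is unsatisfiable. Then every path from the entrance to the exit of any $G_i$ has at most $b$ vertices. This is clear for $i=0$. For $i\ge1$, a path that leaves the top copy of $H$ does so at $t_1$ and returns at $s_2$, which would give the two disjoint paths in $H$.

Now let $P$ be any path in $G_d$. The copies of $G_0,\dots,G_d$ used in the construction form a binary tree with $d+1$ levels. Call a copy *special* if it contains an end of $P$. There are at most $2(d+1)$ special copies, and each has $b$ vertices outside its children. Every other vertex of $P$ lies in one of the at most $4(d+1)$ non-special children of special copies. Such a child has one entering arc and one leaving arc. So $P$ either avoids it or crosses it once from entrance to exit, using at most $b$ vertices. Therefore $|P|\le6(d+1)b$.

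Choose $d=\lceil(13b/c)^{1/(1+\varepsilon)}\rceil$. Since $\log n\ge d$,

$$c\log^{2+\varepsilon}n\ge c\,d^{2+\varepsilon}\ge13bd>6(d+1)b.$$

Hence, for large $m$, the assumed algorithm returns a path on more than $6(d+1)b$ vertices in $G_d$ if and only if the formula is satisfiable. The total running time is $n^{\mathcal{O}(1)}=2^{\mathcal{O}(m^{1/(1+\varepsilon)})}$. □
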